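\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\Bbbk}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\Sq}{[0,1]^2}
\newcommand{\si}{\sigma}\newcommand{\al}{\alpha}\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}\newcommand{\ga}{\gamma}\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{prob}{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\begin{document}

\title{Wild automorphisms of the second Weyl algebra and of generalized Weyl algebras of rank two}
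\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the second Weyl algebra over a field of characteristic zero has wild automorphisms. The same is true of every classical generalized Weyl algebra of rank two, and of the polynomial Poisson algebra in four variables. The main tool is a reduction theorem for ad-nilpotent elements: if the height of such an element can be lowered by a tame automorphism, then it can be lowered by one which preserves a weight filtration attaining that height. As an application we show that the images of the distinguished maximal commutative subalgebra under automorphisms fall into infinitely many orbits of the tame group.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\K$ be an algebraically closed field of characteristic zero. Put $R=\K[u_1,\ldots,u_n]$, define $\si_i\in\Aut_\K(R)$ by $\si_i(u_j)=u_j-\delta_{ij}$, and let $t_i\in\K[u_i]$ have degree $d_i\ge1$. The \emph{classical generalized Weyl algebra} (GWA) $A=R(\si,t)$ of rank $n$, due to Bavula \cite{Bav}, is generated over $R$ by $X_1,Y_1,\ldots,X_n,Y_n$ with relations
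\[
X_ir=\si_i(r)X_i,\qquad Y_ir=\si_i^{-1}(r)Y_i,\qquad Y_iX_i=t_i,\qquad X_iY_i=\si_i(t_i)
\]
for $r\in R$, where generators with different indices commute. The choice $t_i=u_i$ gives the Weyl algebra $W_n$. The algebra $A$ is $\Z^n$-graded with $A_g=RZ^{(g)}$. Here $Z^{(g)}$ is the product over $i$ of $X_i^{g_i}$ (if $g_i\ge0$) or $Y_i^{-g_i}$ (if $g_i<0$). By results of Hartwig and \"Oinert \cite{HO}, $R$ is maximal commutative in $A$, and $A$ is simple exactly when no two zeros of the same $t_i$ differ by a non-zero integer.

Each $Z=Z^{(g)}$ is \emph{ad-nilpotent}, meaning that $\ad Z$ is locally nilpotent. It therefore gives rise to the \emph{elementary} automorphisms $E(\la,Z)=\exp(\la\ad Z)$, $\la\in\K$. Let $\Nm$ be the group of automorphisms $\nu$ with $\nu(R)=R$. The \emph{tame group} $\T$ is generated by $\Nm$ and the elementary automorphisms, and an automorphism outside $\T$ is \emph{wild}. For $W_n$ this is the usual notion: $\T$ is generated by the affine symplectic automorphisms and the maps $\exp\ad S(X_1,\ldots,X_n)$, where $S$ is a polynomial.

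\begin{prob}
Is every automorphism of $A$ tame?
\end{prob}
In rank one the answer is yes. Dixmier proved this for $W_1$ \cite{D68} and for the infinite-dimensional primitive quotients of $U(\mathfrak{sl}_2)$ \cite{D73}, and Bavula and Jordan proved it for all classical GWAs \cite{BJ} (see also \cite{Cas}). For $W_n$, Belov-Kanel and Kontsevich \cite{BK} identified $\T$ with the group of tame polynomial symplectomorphisms of $\K^{2n}$. To our knowledge it has remained open, for every $n\ge2$, whether $\T=\Aut_\K(W_n)$. Our first main result (Theorem \ref{thm:wild}) settles the case of rank two.

\begin{thmA}
Every classical GWA of rank two has wild automorphisms. In particular, put $\Delta=X_1Y_2+X_2^2\in W_2$. Then $\varphi=\exp\ad(\Delta^2/2)$ is a wild automorphism of $W_2$, and no tame automorphism sends a generator to $\varphi(X_2)=X_2+X_1\Delta$.
\end{thmA}
The automorphism $\varphi$ is defined over $\mathbb Q$, so $W_2$ has wild automorphisms over every field of characteristic zero. Its formula is modelled on Nagata's automorphism of a polynomial ring in three variables \cite{Nag}, which Shestakov and Umirbaev proved to be wild \cite{SU}. The last assertion is an analogue of a theorem of Umirbaev and Yu \cite{UY}. As we explain in Section \ref{sec:comparison}, these results do not apply to $W_2$.

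To prove wildness one needs an answer to the following question.
\begin{prob}
How far can a given element of $A$ be simplified by tame automorphisms?
\end{prob}
Let $n=2$. For $w\in\Sq$, let $v_w$ be the degree function on $A$ in which $u_i$, $X_i$ and $Y_i$ have weights $1$, $d_iw_i$ and $d_i(1-w_i)$. The \emph{height} of $f\in A\setminus\{0\}$ is $\mu(f)=\min_w v_w(f)$. Let $G_w\subseteq\T$ be generated by the rescalings $(X_i,Y_i)\mapsto(\la_iX_i,\la_i^{-1}Y_i)$ and the $E(\la,Z)$ with $v_w(Z)\le1$. This group preserves $v_w$. The second main result is proved in Section \ref{sec:reduction}.

\begin{thmB}
Let $A$ be a classical GWA of rank two and let $f\in A\setminus\K$ be ad-nilpotent. Suppose that $\mu(\ga f)<\mu(f)$ for some $\ga\in\T$. Then there are $w\in\Sq$ with $v_w(f)=\mu(f)$ and $\eta\in G_w$ with $\mu(\eta f)<\mu(f)$. Every sequence of such reductions terminates, and it does so at an element of least height in $\T f$.
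\end{thmB}
The use of Newton polygons goes back to Dixmier \cite{D68}. The idea of letting a tame group act on a space of monomial degree functions is taken from Lamy and Przytycki \cite{LP}. We study the function $v\mapsto v(f)$ on such a space, and show that at each point the directions in which it decreases form a connected set. For reductive groups, statements of this kind follow from Kempf's theory of instability \cite{Kem}. The groups $G_w$ are usually not reductive, and we rely instead on the structure of nilpotent Hamiltonians (Section \ref{sec:ham}).

The last question concerns the subalgebra $R$. Every image of $R$ under an automorphism is a maximal commutative subalgebra over which $A$ is a GWA.
\begin{prob}
Are all these subalgebras conjugate under the tame group?
\end{prob}
\begin{thmC}
For every classical GWA of rank two, the subalgebras $\varphi(R)$ with $\varphi\in\Aut_\K(A)$ form infinitely many $\T$-orbits. In particular $\T$ has infinite index in $\Aut_\K(A)$.
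\end{thmC}
This is Corollary \ref{cor:orbits}. We close by comparing our results with the commutative case. Ranks $n\ge3$ are not treated here.

\section{Preliminaries}
From now on $n=2$.

\subsection{Notation and definitions}
Let $D$ be a locally nilpotent derivation of a commutative $\K$-domain $B$, and put $\delta(a)=\max\{k\mid D^ka\ne0\}$ for $a\neq0$. We use three standard facts \cite[Chapter 1]{Fre}.
\begin{enumerate}[{\rm (D1)}]
\item $\delta(ab)=\delta(a)+\delta(b)$. Hence every factor of a non-zero element of $\ker D$ lies in $\ker D$, and $Da\in aB$ implies $Da=0$.
\item If $Ds=1$, then $B$ is the polynomial ring $(\ker D)[s]$.
\item (Vasconcelos \cite{Vas}.) An extension of $D$ to a derivation of a domain integral over $B$ is locally nilpotent.
\end{enumerate}

Let $P=\K[x_1,y_1,x_2,y_2]$ be the Poisson algebra with $\{y_i,x_j\}=\delta_{ij}$ and $\{x_1,x_2\}=\{y_1,y_2\}=0$. We call $F\in P$ \emph{nilpotent} if $\ad F=\{F,\cdot\}$ is locally nilpotent. The \emph{exponent} of a monomial $x^\al y^\be$ is $\al-\be\in\Z^2$. The \emph{Newton polygon} $N(F)$ is the convex hull of the exponents of the monomials of $F$. A monomial is \emph{pure} if it is divisible by neither $x_1y_1$ nor $x_2y_2$, and $M_m$ denotes the pure monomial with exponent $m$.

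For $l\in\mathbb R^2$, the \emph{$l$-degree} of a monomial with exponent $m$ is $l\cdot m$. The bracket has $l$-degree zero, so the top $l$-form of a nilpotent element is nilpotent.

For $w\in\Sq$, give $x_i$ and $y_i$ the \emph{weights} $w_i$ and $1-w_i$. The word \emph{homogeneous} refers to these weights. The bracket lowers weight by $1$. Replacing $w$ by $w+\ep l$ adds $\ep\,l\cdot m$ to the weight of a monomial with exponent $m$. The weight $|m|_w$ of $M_m$ is a convex function of $m$, linear on each quadrant. We call $w$ \emph{interior} if $w\in(0,1)^2$.

By \emph{renaming the variables} we mean interchanging the two indices, or replacing $(x_i,y_i)$ by $(y_i,-x_i)$.

\subsection{Weight filtrations}
Let $\Gamma$ be the group of rescalings $(x_i,y_i)\mapsto(\zeta_ix_i,\zeta_i^{-1}y_i)$ with $\zeta_i^{d_i}=1$. Put
\[\bar u_i=x_iy_i/d_i,\qquad \bar X_i=x_i^{d_i},\qquad \bar Y_i=\kappa_iy_i^{d_i},\]
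where $\kappa_i\in\K$ is chosen so that $\bar Y_i\bar X_i$ is the leading term of $t_i(\bar u_i)$. Putting bars on all letters maps the basis $\{u_1^{k_1}u_2^{k_2}Z^{(g)}\}$ of $A$ to a basis of $P^\Gamma$ consisting of multiples of monomials. This gives a linear isomorphism $A\to P^\Gamma$.

We let $v_w(a)$ be the largest weight occurring in the image of $a\in A$, and call the component of that weight the \emph{symbol} of $a$ at $w$. Thus $w\mapsto v_w(a)$ is convex and piecewise linear. A \emph{root} is an element $Z^{(g)}$ with $g\ne0$, or the corresponding pure monomial in $P^\Gamma$.

\begin{lemma}\label{lem:gr}
Let $w\in\Sq$.
\begin{enumerate}[{\rm (i)}]
\item $v_w$ defines an algebra filtration with $v_w([a,b])\le v_w(a)+v_w(b)-1$, and the associated graded Poisson algebra is $P^\Gamma$.
\item Roots are ad-nilpotent. The symbol of an ad-nilpotent element is nilpotent.
\item If $Z$ is a root with $v_w(Z)\le1$, then $E(\la,Z)$ preserves $v_w$. It acts on $P^\Gamma$ trivially if $v_w(Z)<1$, and as $\exp(\la\ad\bar Z)$ if $v_w(Z)=1$.
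\end{enumerate}
\end{lemma}
\begin{proof}
The defining relations differ from those of $P^\Gamma$ only by terms with lower powers of the $u_i$. Comparing the commutators of the generators with their brackets gives (i), and (iii) follows from (i) and (ii).

Inverting one of $X_i,Y_i$ for each $i$ embeds $A$ in a skew group algebra $R\rtimes\Z^2$. This can be done so that a given root becomes a group element, and the commutator with a group element lowers the degree in $u_1,u_2$. So roots are ad-nilpotent. Finally, the symbol of an ad-nilpotent element acts locally nilpotently on $P^\Gamma$ by (i), and hence on $P$ by (D3).
\end{proof}

\begin{lemma}\label{lem:normalizer}
Each $\nu\in\Nm$ permutes the lines $\K X_1,\K Y_1,\K X_2,\K Y_2$. It permutes the functions $v_w$ according to a symmetry of the square, it preserves heights, and it normalizes the set of elementary automorphisms.
\end{lemma}
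\begin{proof}
Since $A_g=\{a\mid ar=\si^g(r)a\ \text{for all } r\in R\}$, the map $\nu$ permutes the $A_g$ by an automorphism of $\Z^2$ and acts on $R$ by an affine substitution. The ideal $A_{-g}A_g$ of $R$ is generated by a product of $d_1|g_1|+d_2|g_2|$ linear factors. For $g\ne0$, these factors define parallel lines exactly when $g$ lies on a coordinate axis. So $\nu$ acts on $\Z^2$ by a signed permutation compatible with the $d_i$, and $\nu(u_i)\in\pm u_j+\K$. As $A_g$ is free over $R$ on $Z^{(g)}$, the assertions follow.
\end{proof}

\subsection{Automorphisms preserving a filtration}
For interior $w$, let $\bar G_w$ be the group of automorphisms of $P$ generated by the rescalings $(x_i,y_i)\mapsto(\la_ix_i,\la_i^{-1}y_i)$ and the maps $\exp(\la\ad Z)$, where $Z\in P^\Gamma$ is a root of weight one.

\begin{lemma}\label{lem:groups}
Let $w$ be interior.
\begin{enumerate}[{\rm (i)}]
\item $G_w$ and $\bar G_w$ induce the same group of automorphisms of $P^\Gamma$. The kernel of the action of $G_w$ is generated by the $E(\la,Z)$ with $v_w(Z)<1$.
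\item Let $l\in\mathbb Q^2$. An element of $\bar G_w$ which does not raise the $l$-degree of any variable is a product of rescalings and maps $\exp(\la\ad M_m)$, where $M_m$ is a root of weight one with $l\cdot m\le0$.
\item If $M_m$ and $M_{-m}$ are roots of weight one, then the Weyl element of the group $SL_2$ which they generate is induced by an element of $G_w\cap\Nm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both groups act faithfully on finite-dimensional spaces and are generated by connected algebraic subgroups. So they are connected algebraic groups, whose Lie algebras are generated by those of these subgroups \cite[2.2 and 7.6]{Bor}. The elements of $A$ of weight at most one form a Lie algebra spanned by $1,u_1,u_2$ and roots. Its quotient by $\K$ is thus the Lie algebra of $G_w$. Likewise, the Lie algebra of $\bar G_w$ is the component of weight one of $P^\Gamma$.

(i) The first claim follows from Lemma \ref{lem:gr}(iii). The kernel is unipotent, hence connected, and its Lie algebra is spanned by the roots of weight less than one.

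(ii) Such an element has a limit under conjugation by the cocharacter determined by $l$. The limit has the same determinant, so it lies in $\bar G_w$. The elements having a limit form a connected subgroup, whose Lie algebra is the part of non-positive $l$-degree \cite[Theorem 13.4.2]{Spr}.

(iii) The corresponding Weyl element of $G_w$ normalizes the torus of rescalings. It therefore preserves $\K+\K u_1+\K u_2$.
\end{proof}

\section{Nilpotent Hamiltonians in four variables}\label{sec:ham}

\begin{lemma}\label{lem:vertex}
Let $F\in P$ be non-zero and nilpotent.
\begin{enumerate}[{\rm (i)}]
\item If $m_i\ge0$ on $N(F)$, then $F$ does not involve $y_i$. If $m_i\le0$ on $N(F)$, then $F$ does not involve $x_i$.
\item The part of $F$ belonging to a vertex $m$ of $N(F)$ is a multiple of $M_m$. In particular, if $F$ is homogeneous of weight $d$, then $|m|_w=d$.
\end{enumerate}
\end{lemma}
\begin{proof}
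If $m_i\ge0$ on $N(F)$, then $x_i$ divides $\partial F/\partial y_i=\{F,x_i\}$, which therefore vanishes by (D1). The other case is symmetric. The part belonging to a vertex is a top $l$-form, so it is nilpotent and (i) applies to it.
\end{proof}

In the rest of this section $w$ is interior.

\begin{lemma}\label{lem:factors}
Let $F\ne0$ be homogeneous and nilpotent. Then the irreducible factors of $F$ are nilpotent and commute with each other.
\end{lemma}
\begin{proof}
Put $D=\ad F$ and $C=\ker D$. Write $F=G^eF_1$ with $G$ irreducible and prime to $F_1$. Then $G\in C$ by (D1). For $a\in C$ we have $eF_1\{G,a\}+G\{F_1,a\}=0$, so $G$ divides $\{G,a\}$. The quotient lies in $C$ by (D1).

Thus $\partial=G^{-1}\ad G$ is a derivation of $C$. It lowers weight by one, so it is locally nilpotent. Since $\partial G=0$, also $\ad G=G\partial$ is locally nilpotent on $C$. Now $\ad G$ commutes with $D$, and $D^k$ embeds $\ker D^{k+1}/\ker D^k$ in $C$. Hence $\ad G$ is locally nilpotent on $P$.

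If $G'$ is an irreducible factor prime to $G$, then $\{G,G'\}$ is divisible by $GG'$ but has smaller weight. So it is zero.
\end{proof}

The next two results show that certain nilpotent elements whose Newton polygon is a segment can be turned into monomials.

\begin{lemma}\label{lem:origin}
Let $F\in P^\Gamma$ be non-constant, homogeneous and nilpotent, and let $N(F)$ be a segment containing $0$. Then there are $\la\in\K$ and a root $Z$ of weight one, with exponent parallel to $N(F)$, such that $\exp(\la\ad Z)F$ is a multiple of a monomial.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:vertex}, $0$ is not an end of $N(F)$. Renaming the variables, we may assume that $N(F)\subseteq\mathbb Rm$, where $m\in\Z_{\ge0}^2$ is primitive. Put $e=m_1+m_2$ and $B=\K[x^m,y^m,x_1y_1,x_2y_2]$, so that $F\in B$.

Choose $s_i\in\K$ with $s_i^2=m_i/e$, and substitute $x_i=s_i\xi$, $y_i=s_i\zeta$. This maps $B$ onto $\K[\xi^e,\zeta^e,\xi\zeta]$. A check on the four generators shows that the map is a Poisson homomorphism for the bracket $\{\zeta,\xi\}=1$. It preserves weights if $\xi$ has weight $|m|_w/e$ and $\zeta$ has weight $1-|m|_w/e$.

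The image $F_0$ of $F$ is nilpotent in $\K[\xi,\zeta]$ by (D3). It contains a power of $\xi$ and a power of $\zeta$, which come from the ends of $N(F)$. Its irreducible factors are therefore binomials $\zeta^b+\kappa\xi^a$ with fixed $a,b$. Two different binomials of this form do not commute. By Lemma \ref{lem:factors}, $F_0$ is a multiple of a power of a single one, and this binomial is nilpotent. For its derivation we have
\[\delta(\xi)-1=(b-1)\delta(\zeta),\qquad \delta(\zeta)-1=(a-1)\delta(\xi),\]
so $a=1$ or $b=1$. By symmetry let $b=1$.

Since $F_0\in\K[\xi^e,\zeta^e,\xi\zeta]$, the integer $e$ divides $a+1$. The monomial $Z=(x^m)^{(a+1)/e}$ has weight one, and for a suitable $\la$ the image of $F'=\exp(\la\ad Z)F$ is a multiple of a power of $\zeta$. So $F'$ contains no power of $x^m$. By Lemma \ref{lem:vertex}(ii), $N(F')$ is a point and $F'$ is a multiple of a monomial.

Finally, $F'$ and $\{Z,F'\}\ne0$ occur, up to scalars, as parts of $F=\exp(-\la\ad Z)F'$ with different exponents. Both are thus $\Gamma$-invariant, and so is $Z$.
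\end{proof}

\begin{prop}\label{prop:chord}
The conclusion of Lemma \ref{lem:origin} also holds if $N(F)$ is a segment whose ends lie in opposite open quadrants.
\end{prop}
\begin{proof}
We may assume that the ends of $F$ are multiples of $y^\be$ and $x^\al$, where all entries of $\al,\be$ are positive. Choose $l\neq0$ orthogonal to $\al+\be$. Each irreducible factor $G$ of $F$ is homogeneous both for $w$ and for $l$, and is nilpotent by Lemma \ref{lem:factors}. Its ends are multiples of monomials $y^{\be'}$ and $x^{\al'}$, and $\al'+\be'$ is a positive multiple of $\al+\be$.

We claim that some entry of $\al'$ or $\be'$ is zero. Suppose not, and let $e$ be the $l$-degree of $G$. If $e=0$, then Lemma \ref{lem:origin} (with $\Gamma$ trivial) shows that an automorphism takes $G$ to a multiple of $x^{\al'}$ or $y^{\be'}$. This contradicts irreducibility.

So $e\ne0$. The element $h=l_1x_1y_1+l_2x_2y_2$ satisfies $\{h,G\}=eG$. Apply (D2) to $\ad G$ on $P[G^{-1}]$, with $s=-h/(eG)$. It shows that every unit of $P[G^{-1}]/(h)$ lifts to a unit of $P[G^{-1}]$, and so has the form $\kappa G^k$ with $\kappa\in\K$ and $k\in\Z$.

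In the interior of the segment $N(G)$, the function $|m|_w$ is smaller than the weight of $G$. So the only pure monomials of $G$ are its two ends. Hence $G$ vanishes on the planes $\Pi_1=\{x_1=y_2=0\}$ and $\Pi_2=\{x_2=y_1=0\}$. On the quadric $h=0$, the function $x_1/x_2=-l_2y_2/(l_1y_1)$ is a unit away from $\Pi_1\cup\Pi_2$. It therefore equals some $\kappa G^k$. But it vanishes along $\Pi_1$, which forces $k>0$, and its inverse vanishes along $\Pi_2$, which forces $k<0$. This proves the claim.

By the claim and Lemma \ref{lem:vertex}(i), each irreducible factor involves only three variables. Being homogeneous for two independent gradings, it is a binomial.

Change notation so that $G=y^\be+\kappa x^\al$ is a factor. Renaming the variables, we may assume that $\be_2=0$, and then $\al_2>0$. There is another factor $G'=y^{\be'}+\kappa'x^{\al'}$ with $\be_2'>0$. Let $e_1,e_2$ be the standard basis of $\Z^2$. The equation $\{G,G'\}=0$ reads
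\[
\kappa'\be_1\al_1'\,y^{\be-e_1}x^{\al'-e_1}
=\kappa\be_1'\al_1\,y^{\be'-e_1}x^{\al-e_1}+\kappa\be_2'\al_2\,y^{\be'-e_2}x^{\al-e_2}.
\]
The last term is non-zero. Hence $\be_1'\al_1=0$, $\be'=(\be_1-1,1)$ and $\al'=(\al_1+1,\al_2-1)$.

Applying the claim to $G'$, we find that either $\be=(1,0)$ or $\al=(0,1)$. The two cases are exchanged by renaming the variables. In the first case, with $Z=x^{\al+e_1}$ and a suitable $\la$, we have
\[G=y_1+\la\,\partial Z/\partial x_1,\qquad G'=y_2+\la\,\partial Z/\partial x_2.\]
Then $Z$ has weight one, and $\exp(\la\ad Z)$ sends $G,G'$ to $y_1,y_2$. As $F$ commutes with $G$ and $G'$, it is sent into $\K[y_1,y_2]$. Being homogeneous for $w$ and $l$, its image is a multiple of a monomial. The invariance of $Z$ follows as in Lemma \ref{lem:origin}.
\end{proof}

\section{Reduction of ad-nilpotent elements}\label{sec:reduction}
Throughout this section $f\in A\setminus\K$ is a fixed ad-nilpotent element.

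\subsection{Chains and their levels}
A \emph{chain} is a finite sequence in $\T$ in which each step has the form $\ga\to\nu\ga$ with $\nu\in\Nm$, or $\ga\to E(\la,Z)\ga$. The \emph{level} of a step of the second kind is
\begin{equation}\label{eq:level}
\min\{v_w(\ga f)\mid w\in\Sq,\ v_w(Z)\le1\},
\end{equation}
and a point $w$ attaining the minimum is a \emph{witness} of the step. The reverse step has the same level. The level of a chain is the largest level of its steps of the second kind, or zero if there are none. By Lemma \ref{lem:normalizer}, the steps of the first kind can be moved to the end of a chain without changing its level.

\begin{lemma}\label{lem:wellorder}
The set of all levels and all heights is well ordered.
\end{lemma}
\begin{proof}
For finite sets $S,S'$ of monomials, write $S\le S'$ if each member of $S$ divides a member of $S'$. Divisibility of monomials is a well-quasi-order by Dickson's lemma, and so is $\le$ by Higman's lemma \cite{Hig}. That is, every infinite sequence has a non-decreasing infinite subsequence. The number \eqref{eq:level} is a non-decreasing function of the pair consisting of $Z$ and the set of monomials of $\ga f$. Hence it cannot decrease strictly along an infinite sequence. Heights are the case $Z=1$.
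\end{proof}

Fix $c>0$. Call $\ga\in\T$ \emph{low} if $\mu(\ga f)<c$. For low $\ga,\ga'$, write $\ga\approx\ga'$ if they are joined by a chain of level less than $c$.

Suppose that $v_w(\ga f)=c$, and let $F$ be the symbol of $\ga f$ at $w$. A vector $l$ is \emph{admissible} if $w+\ep l\in\Sq$ for small $\ep>0$. It is \emph{descending} for $\ga$ if moreover $l\cdot m<0$ on $N(F)$. By convexity, $\ga$ is low if and only if it has a descending vector.

For admissible $l$, let $G_w(l)\subseteq G_w$ be generated by the rescalings and the $E(\la,Z)$ such that $v_{w+\ep l}(Z)\le1$ for all small $\ep>0$. These roots are those of weight less than one, together with the $M_m$ of weight one with $l\cdot m\le0$. Considering the points $w+\ep l$, we see that
\begin{equation}\label{eq:basic}
\text{if $l$ is descending for $\ga$ and $\eta\in G_w(l)$, then $\eta\ga\approx\ga$.}
\end{equation}

\begin{lemma}\label{lem:flat}
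Suppose that $v_w(\ga f)=v_{w'}(\ga f)=\mu(\ga f)=c$ with $w\ne w'$. Then $G_w\ga\cap G_{w'}\ga$ contains a low element.
\end{lemma}
\begin{proof}
Let $F$ be the symbol of $\ga f$ at the midpoint of $w$ and $w'$. Its exponents are orthogonal to $w'-w$.

Suppose that the midpoint lies on a side of the square, say $w_1=0$. Then $F\in\K[x_1,y_1]$ by Lemma \ref{lem:vertex}(i). As $F$ is homogeneous of positive weight, it is divisible by $y_1$, so it does not involve $x_1$ by (D1). Then $(1,0)$ is descending, which contradicts $\mu(\ga f)=c$.

So the midpoint is interior, and $0\in N(F)$ because $\ga$ is not low. By Lemma \ref{lem:origin}, some $E(\la,Z)$ turns $F$ into a multiple of a non-constant pure monomial. Thus $E(\la,Z)\ga$ is low. The root $Z$ has weight one at the midpoint and exponent orthogonal to $w'-w$. Hence it has weight one at both $w$ and $w'$.
\end{proof}

The key step is the following proposition. Its proof occupies the next two subsections.

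\begin{prop}\label{prop:link}
Suppose that $v_w(\ga f)=c$. If $\ga_1,\ga_2\in G_w\ga$ are low, then $\ga_1\approx\ga_2$.
\end{prop}

\subsection{Interior weights}
\begin{proof}[Proof of Proposition \ref{prop:link} for interior $w$]
Let $F$ be the symbol of $\ga f$. A \emph{frame} is the image of $(x_1,y_1,x_2,y_2)$ under an element of $\bar G_w$, and its members are its \emph{coordinates}. They are homogeneous and $\Gamma$-semi-invariant. We denote the coordinate conjugate to $p$ by $p^*$, and we ignore non-zero scalar factors of coordinates.

If $\eta\in G_w$ and $\bar\eta\in\bar G_w$ agree on $P^\Gamma$, then the symbol of $\eta\ga f$ is $\bar\eta(F)$. This is the polynomial expressing $F$ in the frame $\bar\eta^{-1}(x_1,y_1,x_2,y_2)$. By Lemma \ref{lem:groups}(i) and \eqref{eq:basic}, low elements with the same frame are equivalent under $\approx$. So we may keep $F$ fixed, and speak of low frames and their equivalence. A frame is low if and only if the Newton polygon of $F$ in that frame does not contain $0$.

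Parts (ii) and (iii) of Lemma \ref{lem:groups} give two rules.
\begin{enumerate}[{\rm (a)}]
\item Let $l\in\mathbb Q^2$ be descending for a frame. Suppose that no coordinate of a second frame has larger $l$-degree, computed in the first frame, than the corresponding coordinate of the first. Then the two frames are equivalent.
\item Suppose that two coordinates $p,q$ of a low frame have the same weight and the same $\Gamma$-character. Then an equivalent frame is obtained by permuting the coordinates so that $p$ and $q$ are interchanged. Indeed, $pq^*$ and $qp^*$ are opposite roots of weight one.
\end{enumerate}
Let $C=\ker\ad F$.

\emph{Step 1. Every low frame is equivalent to one having a coordinate in $C$.}
If $N(F)$ lies in a closed half-plane bounded by a coordinate axis, this follows from Lemma \ref{lem:vertex}(i). Otherwise the cone spanned by $N(F)$, whose angle is less than $\pi$, has its boundary rays in opposite open quadrants. Let $m,m'$ be the vertices on these rays, and define $l$ by $l\cdot m=l\cdot m'=-1$.

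All vertices lie on the boundary of the convex set $\{|\cdot|_w\le c\}$, which has $0$ in its interior. Hence $l\le-1$ on $N(F)$. So $l$ is descending, and the top $l$-form of $F$ has Newton polygon $[m,m']$. By Proposition \ref{prop:chord} and (a), there is an equivalent frame in which this top form is a multiple of $M_m$ or $M_{m'}$.

The vertices of the new Newton polygon lie on the part of the curve $|\cdot|_w=c$ where $l\le-1$. This is the arc from $m$ to $m'$, and one of its ends is no longer a vertex. So the cone has become strictly smaller. As the arc contains only finitely many lattice points, this can happen only finitely often.

\emph{Step 2. Two low frames with a common coordinate $p\in C$ are equivalent.}
By (b), we may assume that $p$ has the same position in both. Write the frames as $(p,p^*,q,q^*)$ and $(p,\tilde p^*,\tilde q,\tilde q^*)$. The elements $F$, $\tilde q$, $\tilde q^*$ and $\tilde p^*-p^*$ commute with $p$, so they lie in $\K[p,q,q^*]$.

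Let $l$ give $p,p^*,q,q^*$ the degrees $-1,1,0,0$. If $p$ divides $F$, then $l$ is descending and (a) applies.

Otherwise the top $l$-form of $F$ is $F|_{p=0}$. It is nilpotent, and its Newton polygon lies on an axis and misses $0$. By Lemma \ref{lem:vertex}, it is a multiple of a power of $q$ or $q^*$, say of $q$. The same holds in the second frame, so by (b) we may assume that $\tilde q\equiv q$ modulo $p$. Then $\tilde q^*\in q^*+\K[q]$ modulo $p$. Now give $p,p^*,q,q^*$ the degrees $-1,1,-\ep,\ep$, with $\ep>0$ small and rational. This vector is descending, and (a) applies again.

\emph{Step 3.} Among the non-constant, homogeneous, $\Gamma$-semi-invariant elements of $C$, fix one of least weight and call it $k$. We show that if a low frame $(p,p^*,q,q^*)$ has $p\in C$, then there is a low frame containing both $p$ and $k$. By Steps 1 and 2, this finishes the proof.

The weight of $k$ is at most that of $p$, and hence less than one. So all monomials of $k$ are pure. The element $\{p,k\}\in C$ has smaller weight than $k$, so it is a constant.

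Suppose that $\{p,k\}\neq0$. We may assume that $k=p^*+k_0$ with $k_0\in\K[p,q,q^*]$. Let $M$ be a monomial of $k_0$ with the least power of $p$. Then $pM$ is a root of weight one. A change of frame by $\exp(\la\ad pM)$ fixes $p$, removes $M$ from $k_0$, and creates only monomials with higher powers of $p$. After finitely many such changes we have $k=p^*$. Now $F$ commutes with $p$ and $p^*$, so $F\in\K[q,q^*]$. Either the frame is low, or Lemma \ref{lem:origin} makes it low without changing $p$ and $p^*$.

Suppose that $\{p,k\}=0$. Comparing weights gives $k=\kappa p+k_0$ with $\kappa\in\K$ and $k_0\in\K[q,q^*]$. If $k_0=0$, we are done. Otherwise $k_0\in C$, and $k_0$ is irreducible by (D1) and the choice of $k$. One of $q,q^*$ has weight at least $1/2$, so we may assume that $k_0=q+\kappa'(q^*)^j$. Changes of frame using the roots $(q^*)^{j+1}$ (if $\kappa'\ne0$) and $pq^*$ (if $\kappa\ne0$) fix $p$ and make $k$ a coordinate. Then $F\in\K[p,k]$, so the new frame is low.
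\end{proof}

\subsection{Boundary weights}
\begin{proof}[Proof of Proposition \ref{prop:link} for $w$ on the boundary]
Renaming the variables, we may assume that $w_1=0$ and $w_2\le1/2$. Being descending is an open condition, so it suffices to consider vectors $l$ pointing into the interior of the square. We normalize them as in the following table, which also lists the possible roots of weight one ($i\ge0$).
\[
\begin{array}{lll}
0<w_2<1/2: & l=(1,s),\ s\in\mathbb R, & y_1,\ \ x_1^ix_2^j\ \ (j=1/w_2),\\
w_2=1/2: & l=(1,s),\ s\in\mathbb R, & y_1,\ \ x_1^ix_2^2,\ \ x_1^iy_2^2,\\
w_2=0: & l=(1-s,s),\ 0<s<1,\quad & x_1^iy_2,\ \ x_2^iy_1.
\end{array}
\]
Let $J$ be the interval formed by these vectors. A point $l\in J$ is a \emph{wall} of a root $M_m$ of weight one if $l\cdot m=0$. The walls form a discrete subset of $J$.

Each wall belongs to a single root, with two exceptions. The point $s=0$ in the second row may belong to both $x_2^2$ and $y_2^2$, and the point $s=1/2$ in the third row may belong to both $x_1y_2$ and $x_2y_1$. If an exception occurs, Lemma \ref{lem:groups}(iii), applied at $w+\ep l$, gives an element of $G_w(l)\cap\Nm$ which reflects $J$ in this wall. We then replace $J$ by one of its closed halves. After applying the reflection if necessary, $\ga_1$ and $\ga_2$ have descending vectors $l_1,l_2\in J$. In all cases $G_w$ is generated by the $G_w(l)$ with $l\in J$.

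The group $G_w(l)$ is the increasing union of the $G_{w+\ep l}$ as $\ep\to0$. By Lemma \ref{lem:groups}(i), it has a normal subgroup generated by the $E(\la,Z)$ with $v_{w+\ep l}(Z)<1$ for small $\ep$. The quotient is generated by the rescalings and the roots having $l$ as a wall. The group $G_w(l)$ is constant on each open interval between walls, and is contained in the groups at the ends of that interval.

Mark the walls and the points $l_1,l_2$. Form a graph as follows. Its vertices are the pairs $(G_w(l)\eta,l)$ with $l$ marked and $\eta\in G_w\ga$. Its edges are the pairs $(G_w(l)\eta,I)$, where $I$ is an open interval between consecutive marked points and $l\in I$. The graph is connected, because the groups at the marked points generate $G_w$.

Let $\psi(\eta,l)$ be the $l$-degree of the symbol of $\eta f$ at $w$. This is a well-defined continuous function on the graph, and it is convex in $s$ for fixed $\eta$. Take a shortest edge path from the vertex of $(\ga_1,l_1)$ to that of $(\ga_2,l_2)$. If $\psi<0$ along the path, then $\ga_1\approx\ga_2$ by \eqref{eq:basic}.

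Otherwise, consider the first point at which $\psi$ attains its maximum on the path. By convexity it is a vertex, lying over some $l\in J$. It is not an end of the path, since $\psi\ge0$ there. We derive a contradiction in each of two cases.

Suppose that the two edges of the path at this vertex lie on different sides of $l$. Then $l$ is a wall of at most one root, so $G_w(l)$ equals the group on one of the two sides. The two edges therefore have a common representative $\eta$. This contradicts the convexity of $\psi(\eta,\cdot)$.

Suppose that they lie on the same side. They are distinct, since the path is shortest. By the description of $G_w(l)$ above (and the Bruhat decomposition at an exceptional wall), they have representatives $\eta$ and $E(\la,Z)\eta$ with $\la\ne0$. Here $Z$ has $l$ as a wall, and has positive degree on the side in question. Let $\Phi$ and $\Phi'$ be the top $l$-forms of the two symbols. They are nilpotent, they have weight $c$ and the same $l$-degree $\psi\ge0$, and $\Phi'=\exp(\la\ad\bar Z)\Phi$. By Lemma \ref{lem:vertex}, their vertices are lattice points $m$ with
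\begin{equation}\label{eq:line}
l\cdot m=\psi,\qquad |m|_w=c.
\end{equation}
Since $\psi$ is maximal, it does not increase as we leave the vertex along either edge. Up to renaming the variables, there are two possibilities.
\begin{itemize}
\item $w_2>0$ and $\bar Z=x_1^ix_2^j$. The edges lie on the side of larger $s$, so all vertices of $\Phi$ and $\Phi'$ have $m_2\le0$. On this half-plane, $|m|_w$ strictly decreases in the direction $(i,j)$, so \eqref{eq:line} has only one such solution. It has $m_2<0$, because $m_2=0$ would give $m_1\ge0$ and $|m|_w=0$.
\item $w_2=0$ and $\bar Z$ is a multiple of $x_1^iy_2$ with $i\ge1$. The edges lie on the side of smaller $s$, so all vertices have $m_1\le m_2$. Then $\psi\ge0$ gives $m_2\ge0$, and hence $m_1=-c$. Again \eqref{eq:line} has only one such solution.
\end{itemize}
In both cases $\Phi$ and $\Phi'$ are multiples of the same monomial $M_m$, and $\{\bar Z,M_m\}\ne0$. This is incompatible with $\Phi'=\exp(\la\ad\bar Z)\Phi$.
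\end{proof}

\subsection{The reduction theorem}
\begin{theorem}\label{thm:peak}
Any two elements $\ga,\ga'\in\T$ are joined by a chain of level at most $\max\{\mu(\ga f),\mu(\ga'f)\}$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:wellorder}, there is a chain from $\ga$ to $\ga'$ of least level $c$. Suppose that $c$ exceeds the stated bound. Then $c>0$, and $\ga,\ga'$ are low. Move the steps of the first kind to the end of the chain and discard them. We obtain a chain $\ga_0,\ldots,\ga_r$ with low ends and witnesses $w^{(1)},\ldots,w^{(r)}$. It is enough to show that $\ga_0\approx\ga_r$, since this contradicts the choice of $c$.

A step of level less than $c$ joins two low elements, which are then equivalent. To a step $\ga_{j-1}\to\ga_j$ of level $c$, attach the coset $G_{w^{(j)}}\ga_j$. It contains both ends of the step, and all its low elements are equivalent by Proposition \ref{prop:link}.

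If $\ga_j$ is not low, then both adjacent steps have level $c$. Their cosets are equal if $w^{(j)}=w^{(j+1)}$, and otherwise they share a low element by Lemma \ref{lem:flat}. Following the chain, we conclude that $\ga_0\approx\ga_r$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Put $c=\mu(f)>0$. By Theorem \ref{thm:peak}, there is a chain of level at most $c$ from $1$ to a low element. We may assume that all its steps are of the second kind and that only its last member is low. Then all its steps have level $c$. Let $w$ be the witness of the first step, so that $v_w(f)=\mu(f)$.

If all witnesses equal $w$, then the last member lies in $G_w$. Otherwise, apply Lemma \ref{lem:flat} where the witness first changes. In both cases $G_w$ contains a low element. The last assertion of the theorem now follows from Lemma \ref{lem:wellorder}.
\end{proof}

\section{Examples of wild automorphisms}
Put $a=d_1$ and $b=d_2$. The powers of $X_1$ form an Ore set in $A$. On the localization, $\ad(X_1^{-1}X_2^3)$ is locally nilpotent, by the argument of Lemma \ref{lem:gr}(ii). Define
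\[
\theta=\exp\big(-\tfrac13\ad(X_1^{-1}X_2^3)\big),\qquad \Delta=X_1^b\,\theta(Y_2).
\]
The automorphism $\theta$ fixes $X_1$ and $X_2$. Since $(\ad X_2^3)^{b+1}(Y_2)=0$, we have $\Delta\in A$. For $r\ge2$, the element $\Delta^r=\theta(X_1^{rb}Y_2^r)$ is ad-nilpotent. So we can define
\[
\varphi_r=\exp\ad(\Delta^r/r)\in\Aut_\K(A),\qquad f_r=\varphi_r(X_2).
\]

\begin{theorem}\label{thm:wild}
For $r\ge2$, the least height of an element of $\T f_r$ is
\[c_r=(rb-1)(b-\tfrac13)>0.\]
Consequently no tame automorphism sends one of $X_1,Y_1,X_2,Y_2$ to $f_r$, and $\varphi_r$ is wild.
\end{theorem}
\begin{proof}
Let $w=(0,\frac1{3b})$. The filtration $v_w$ extends to the localization, with $X_1^{-1}$ of weight zero, and $X_1^{-1}X_2^3$ has weight one. So $\theta$ preserves the filtration. On symbols it fixes $x_1,x_2$ and sends $y_2$ to $y_2+b\,x_1^{-a}x_2^{3b-1}$. We have
\[
f_r=\theta\Big(\sum_{k=0}^b\frac{1}{r^k\,k!}\,X_1^{rbk}(\ad Y_2^r)^k(X_2)\Big).
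\]
The $k$th summand has weight at most $\frac13+k\big(r(b-\frac13)-1\big)$, and this bound increases strictly with $k$. The last summand is a non-zero multiple of $X_1^{rb^2}Y_2^{rb-1}$, and attains the bound. With $e=b(rb-1)$, the symbol of $f_r$ at $w$ is therefore a multiple of
\[x_1^{ab}\,\big(x_1^ay_2+b\,x_2^{3b-1}\big)^e,\]
which has weight $c_r$.

The roots of weight one at $w$ are of the form $x_1^ix_2^{3b}$ or $y_1$. The first kind adds a multiple of $x_1^ix_2^{3b-1}$ to $y_2$ and fixes $x_1,x_2$. The second kind translates $x_1$. Hence, for every $\eta\in G_w$, the symbol of $\eta f_r$ is a multiple of
\[q^b\,\big(q\,y_2+q'x_2^{3b-1}\big)^e,\]
where $q,q'\in\K[x_1]$ are coprime and $q$ is non-constant. In particular $q'\neq0$, and the symbol contains monomials $x_1^iy_2^e$ and $x_1^jx_2^{(3b-1)e}$ with $i,j>0$. For $w'\in\Sq$ it follows that
\[
v_{w'}(\eta f_r)\ \ge\ w_1'+e\max\{1-w_2',\,(3b-1)w_2'\}.
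\]
The right-hand side is at least $c_r$, with equality only for $w'=w$.

Thus $w$ is the only point at which $f_r$ attains its height $c_r$, and no element of $G_w$ lowers this height. The element $f_r$ is ad-nilpotent, being an image of $X_2$. By Theorem B, no tame automorphism lowers its height. The remaining assertions hold because the four generators have height zero.
\end{proof}

\begin{exmp}
In $W_2$ we have $\Delta=X_1Y_2+X_2^2$. The automorphism $\varphi_2$ fixes $X_1$ and $\Delta$, and
\[
\varphi_2(X_2)=X_2+X_1\Delta,\qquad \varphi_2(Y_2)=Y_2-\Delta X_2-X_2\Delta-X_1\Delta^2.
\]
This is the automorphism of Theorem A.
\end{exmp}

\begin{corollary}\label{cor:orbits}
The maximal commutative subalgebras $\varphi_r(R)$, $r\ge2$, lie in infinitely many $\T$-orbits, and $\T$ has infinite index in $\Aut_\K(A)$.
\end{corollary}
\begin{proof}
Attach to an automorphism $\varphi$ the set of least heights of the orbits $\T\varphi(Z)$, for $Z\in\{X_1,Y_1,X_2,Y_2\}$. By Lemma \ref{lem:normalizer}, this set depends only on the double coset $\T\varphi\Nm$, that is, on the $\T$-orbit of $\varphi(R)$. For $\varphi=\varphi_r$ it contains $c_r$, and $c_r\to\infty$.
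\end{proof}

\section{Comparison between GWAs and polynomial rings}\label{sec:comparison}

On $X_1,X_2,Y_2\in W_2$, the automorphism $\varphi_2$ is given by a noncommutative version of Nagata's formulas. Theorem A nevertheless does not follow from \cite{SU}. Tame automorphisms of $W_2$ need not preserve the subalgebra generated by these three elements, and Nagata's automorphism becomes tame when a fourth commuting variable is added \cite{Smi}.

The methods also differ. The reduction theories of Shestakov and Umirbaev \cite{SU}, Kuroda \cite{Kur}, and Lamy and V\'en\'ereau \cite{LV} fix a degree function and bound the cancellation in a polynomial expression by an inequality for Jacobians. Here the element is fixed and the degree function varies, and Lemma \ref{lem:factors} and Proposition \ref{prop:chord} take the place of that inequality.

Our arguments use $A$ only through its filtrations and their associated graded algebras. They apply equally to the Poisson algebra $P$, with $\Gamma$ trivial, commutators replaced by brackets, and $\Nm$ the group of Poisson automorphisms which permute the variables up to scalars. So Theorem B holds for $P$, and
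\[\exp\ad\big(\tfrac12(x_1y_2+x_2^2)^2\big)\]
is a polynomial symplectomorphism of $\K^4$ which is not a product of affine symplectomorphisms and maps $\exp\ad S(x_1,x_2)$.

Finally, the argument of Smith \cite{Smi} shows that $\varphi_2$ becomes tame in $W_3$. Indeed, $\exp\ad(X_3\Delta)$ and $\exp\ad(\frac12Y_3\Delta)$ are tame, and their group commutator is $\exp\ad(\pm\Delta^2/2)$. Thus Theorem A does not pass to higher rank by adjoining variables. We do not know whether $W_n$ has wild automorphisms for $n\ge3$.

\end{document}
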